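\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,amsfonts}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\DD}{\mathcal{D}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Li}{Li}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Hopf bands, knot complements, and large $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

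\begin{abstract}
The symmetrically colored HOMFLYPT polynomials of a knot are conjectured to come from one series $F_K(x,a,q)$, the large $N$ version of the Gukov--Manolescu invariant, which deforms the Alexander polynomial. We construct this series for every fibered knot. It satisfies all recursions of the colored HOMFLYPT polynomials, it resums their loop expansion, and it is a product of quantum dilogarithms with integer exponents. For arbitrary knots, we prove the corresponding product formula for a dual series. The construction expands the effect of a Hopf plumbing in loops of the fundamental color, and a degree bound coming from Seifert surfaces shows that the expansion converges.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}
Let $K\subset S^3$ be an oriented knot. Write $\Delta_K(x)$ for its Alexander polynomial, taken symmetric and with $\Delta_K(1)=1$, and $P_r(K;a,q)$ for its reduced HOMFLYPT polynomial in the $r$th symmetric color. We look for a single series in $x=q^r$, with coefficients polynomial in $a$, that contains both. In short, we show that every fibered knot has such a series, and that it has the integrality properties expected of a count of holomorphic curves on the knot complement.

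The problem goes back to the work of Diogo and Ekholm \cite{DE}. They recovered $\Delta_K$ from the first order behavior at $a=1$ of the augmentation variety, along the augmentations induced by the Lagrangian knot complement $M_K\subset T^*\R^3$. (Our $x$ and $a$ are their $\mu$ and $Q$.) Moving away from $a=1$ deforms the Alexander polynomial, and for fibered knots they related such a deformation to holomorphic disks on $M_K$. In \cite[Section 8]{DE} and \cite{EGGKPS}, the count of curves of all genera on $M_K$ was proposed as the large $N$ version of the series of Gukov and Manolescu \cite{GM,ParkRank}. This led to a conjecture about knot polynomials \cite{EGGKPS}: there should be a series $F_K(x,a,q)$ that satisfies the recursion of the $P_r$, resums their loop expansion when $a=q^N$, and equals $1$ at $a=q$ and $\Delta_K$ at $a=1$.

We explain the two terms just used. A \emph{recursion} for $K$ is a finite sum $\DD=\sum_{k,l\ge0}\alpha_{kl}\,\hat y^k\hat b^l$, with Laurent polynomials $\alpha_{kl}(x,a,q)$ as coefficients, such that
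\[
\sum_{k,l}\alpha_{kl}(q^r,a,q)\,P_{r+k}(K;q^la,q)=0\quad\text{for all large }r.
\]
On functions of $(x,a)$, the operators $\hat y$ and $\hat b$ act by $x\mapsto qx$ and $a\mapsto qa$. Every knot has non-zero recursions that do not involve $\hat b$, see \cite{GLL}. The minimal one is the quantum $a$-deformed $A$-polynomial. The \emph{loop expansion}, which originates in the Melvin--Morton--Rozansky conjecture \cite{BNG,Roz}, is the identity
\begin{equation}\label{eq:loop}
P_r(K;e^{N\hbar},e^{\hbar})=\Delta_K(x)^{1-N}\exp\Big(\sum_{m\ge1}E_m(x,N)\,\hbar^m\Big),\qquad x=e^{r\hbar}.
\end{equation}
Here $E_m$ is a polynomial in $N$ with coefficients in $\RR=\Q[x^{\pm1},\Delta_K^{-1}]$. We derive it in this form in Proposition \ref{prp:loop}. Our main result proves the conjecture for all fibered knots.

\begin{theorem}\label{t:main}
Let $K$ be a fibered knot of genus $g$. There is an integer $h$ and a series
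\[
f_K(x,a,q)\in 1+x\,\Q(q)[a^{\pm1}][[x]]
\]
such that
\begin{equation}\label{eq:F}
F_K(x,a,q)=\big((-1)^hx^ga^{h/2}\big)^{N-1}f_K(x,a,q),\qquad a=q^N,
\end{equation}
has the following properties, the first of which determines $h$ and $f_K$.
\begin{itemize}
\item[$(i)$] For each integer $N\le1$, $F_K(x,q^N,q)$ is a Laurent polynomial in $x$, and its value at $x=q^r$ is $P_r(K;q^N,q)$ for all $r\ge0$. Moreover, $F_K(x,q,q)=1$ and $F_K(x,1,q)=\Delta_K(x)$.
\item[$(ii)$] Every recursion for $K$ annihilates $F_K$.
\item[$(iii)$] For each integer $N$, setting $q=e^\hbar$ in the coefficients of $F_K(x,q^N,q)$ gives the Laurent expansion at $x=0$ of the right side of \eqref{eq:loop}. In particular, $F_K(x,q^N,q)\to\Delta_K(x)^{1-N}$ as $q\to1$.
\end{itemize}
\end{theorem}

The proof of Theorem \ref{t:main} is completed in Section \ref{ssec:proofmain}.

\begin{remark}\label{r:prefactor}
The first factor in \eqref{eq:F} is a monomial for integer $N$. For general $a$ it is a formal symbol, which $\hat y$ multiplies by $(a/q)^g$ and $\hat b$ multiplies by $(-a)^hx^g$. The integer $h$ is the net number of positive Hopf bands needed to build the fiber surface from a disk. Equivalently, $2g-h$ is the enhanced Milnor number of \cite{NR}.
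\end{remark}

If $F_K$ counts holomorphic curves, then it should factor in the way predicted by Ooguri and Vafa \cite{OV}. Our second result confirms this. We write $(z;q)_k=\prod_{i=0}^{k-1}(1-q^iz)$.

\begin{theorem}\label{t:product}
For every fibered knot $K$ there are integers $\Omega_{d,i,j}$, only finitely many of which are non-zero for each $d$, such that
\[
f_K(x,a,q)=\prod_{d\ge1}\ \prod_{i,j\in\Z}\left(\frac{(a^{i+1}q^{j}x^d;q)_\infty}{(a^{i}q^{j+1}x^d;q)_\infty}\right)^{\Omega_{d,i,j}}.
\]
Consequently, the coefficient of $x^k$ in $f_K$ lies in $(q;q)_k^{-1}\,\Z[a^{\pm1},q^{\pm1}]$, and for every integer $N$ the series $F_K(x,q^N,q)$ has coefficients in $\Z[q^{\pm1}]$.
\end{theorem}

Property $(i)$ forces $\Delta_K$ to be monic, so Theorem \ref{t:main} cannot hold as stated for all knots. What does hold in general is a product formula in the variable dual to $a$.

\begin{theorem}\label{t:all}
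Let $K$ be any knot, of genus $g$. For each $n\ge0$ there is a unique Laurent polynomial $G_n(x,q)$ with $G_n(q^r,q)=P_r(K;q^{1-n},q)$ for all $r\ge0$. There are integers $M_{d,i,j}$, only finitely many of which are non-zero for each $d$, such that
\[
\Psi_K(z,x,q):=\sum_{n\ge0}\frac{G_n(x,q)}{(q;q)_n}\,z^n=\prod_{d\ge1}\ \prod_{|i|\le dg}\ \prod_{j\in\Z}(q^jx^iz^d;q)_\infty^{-M_{d,i,j}}.
\]
The exponents with $d=1$ are given by $\sum_{i,j}M_{1,i,j}x^iq^j=\Delta_K(x)$.
\end{theorem}

Theorems \ref{t:product} and \ref{t:all} are proved in Section \ref{sec:integrality}. Unlike Theorem \ref{t:main}, they use the integrality theorems of Liu and Peng \cite{LP} and of Kontsevich and Soibelman \cite{KS}. In Section \ref{sec:disk} we take their classical limits. This gives the HOMFLYPT counterparts of the disk potential and the deformed Alexander polynomial of \cite{DE}. We do not identify our series with a count of holomorphic curves, nor its classical limit with a branch of the augmentation variety.

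The series $F_K(x,a,q)$ was previously known for particular knots and families, such as the $(2,2p+1)$-torus knots and the figure-eight knot \cite{EGGKPS,Branches,Gruen}. At $N=2$, Park \cite{ParkInverted} constructed it for closures of homogeneous braids, among other knots. Chauhan, Ekholm, and Longhi \cite{CEL} give a flow loop formula for the curve count on $M_K$ when $K$ is fibered, and compare it with the recursion for $(2,2p+1)$-torus knots.

Several ideas in our argument come from earlier work. Up to conventions, the $G_n$ are the Links--Gould polynomials of $\mathfrak{gl}(n|1)$, see \cite{GP,QS}, and their degrees were bounded in terms of the genus by Kohli and Tahar \cite{KT}. Hopf plumbing was used to find the extreme coefficient of non-semisimple invariants of fibered links by L\'opez-Neumann and van der Veen \cite{LV}, see also \cite{LHV}. Strands of the fundamental color serve as probes of a heavily colored knot in \cite{GKS,WZ}, and expanding a twist in polynomials of an encircling loop is Habiro's method \cite{Hab}. The new point is that, once such probes are allowed, plumbing and deplumbing act on the entire series by convergent formulas that do not depend on the rank.

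Here is the plan of the paper. In Section \ref{sec:skein}, we make two local computations in skein theory. In Section \ref{sec:seifert}, we combine them into a degree bound. In Section \ref{sec:plumbing}, we construct $f_K$ by induction over Hopf plumbings. In Section \ref{sec:loop}, we treat the loop expansion and prove Theorem \ref{t:main}. In Section \ref{sec:integrality}, we prove the product formulas. Section \ref{sec:examples} contains examples, and Section \ref{sec:disk} concerns classical limits.

\section{Skein theory in symmetric colors}\label{sec:skein}
In this section we fix conventions and study colored invariants near a pair of parallel strands and near an unknotted component. We are mainly interested in the values $a=q^{1-n}$, $n\ge0$.

\subsection{Conventions}
Put $v=q^{1/2}$, $A=a^{1/2}$, and $\Bbbk=\Q(v)[A^{\pm1}]$. We use the framed HOMFLYPT skein over $\Bbbk$. A positive crossing minus a negative crossing equals $v-v^{-1}$ times their oriented resolution, a positive curl contributes a factor $A$, and a split unknot contributes $\delta=(A-A^{-1})/(v-v^{-1})$. We need the following standard facts, see \cite{AM,ML,LZ}.

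\begin{itemize}
\item[(S1)] The skein of tangles with $k$ inputs at the bottom and $k$ outputs at the top is $H_k\otimes\Bbbk$, where $H_k$ is the Hecke algebra over $\Q(v)$, spanned by braids. The algebra $H_k$ is a product of matrix blocks indexed by the partitions $\lambda$ of $k$. A strand of color $\lambda$ is a cable that carries a minimal idempotent of the block $\lambda$. An element of this block closes up in the solid torus to its trace times the core of color $\lambda$. The unknot of color $\lambda$ has the value
\[
d_\lambda=\prod_{\square\in\lambda}\frac{Av^{c(\square)}-A^{-1}v^{-c(\square)}}{v^{\mathrm{hk}(\square)}-v^{-\mathrm{hk}(\square)}},
\]
where $c$ is the content and $\mathrm{hk}$ is the hook length. A positive curl on a strand of color $(r)$ contributes $\theta_r=A^rv^{r(r-1)}$.
\item[(S2)] A zero-framed circle of color $\mu$ that goes once positively around $k$ parallel strands is central in $H_k\otimes\Bbbk$. It acts on the block $\lambda$ by the Schur function $s_\mu$, evaluated at the power sums
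\[
p_m(\lambda)=\frac{A^m-A^{-m}}{v^m-v^{-m}}+(Av)^m\sum_{i\ge1}\big(q^{m(\lambda_i-i)}-q^{-mi}\big).
\]
\item[(S3)] Two parallel strands of color $(r)$ decompose into the colors $\lambda^j=(2r-j,j)$, $0\le j\le r$, each occurring once. The positive crossing $\sigma$ acts on $\lambda^j$ by $(-1)^jv^{r^2-2rj+j(j-1)}$. Parallel strands of colors $(r)$ and $(1)$ decompose into $(r+1)$ and $(r,1)$, on which the positive full twist acts by $q^r$ and $q^{-1}$, respectively.
\end{itemize}

Let $L$ be a non-empty oriented link. A \emph{light link} is a framed oriented link $J\subset S^3\setminus L$, possibly empty, with all components of color $(1)$. Frame $L$ in any way, give all its components the color $(r)$, and define
\[
\langle L,J\rangle_r=\theta_r^{-w(L)}\,d_{(r)}^{-1}\cdot(\text{skein value of }L\cup J).
\]
Here $w(L)$ is the sum of all entries of the linking matrix of $L$, which is the writhe if the framing is the blackboard framing. The result does not depend on the framing of $L$. Cutting $L$ at a point and using (S1), we see that it lies in $\Bbbk$. We extend it linearly in $J$, and write $\langle L,J\rangle_{r,n}\in\Q(v)$ for its value at $A=v^{1-n}$. For a knot $K$, we have by \cite{Mor,Zhu}
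\begin{equation}\label{eq:Pint}
P_r(K;a,q):=\langle K,\varnothing\rangle_r\in\Z[a^{\pm1},q^{\pm1}].
\end{equation}

Let $\OO\subset\Q(v)[[x]]$ be the ring obtained from $\Q(v)[x]$ by inverting all $1-q^sx^2$, $s\in\Z$. For $e\in\frac12\Z$, an element of $x^e\OO$ can be evaluated at $x=q^r$ for all large $r$, and is determined by these values. We write $\val$ for the lowest exponent of $x$ in a series.

\subsection{Two parallel strands}\label{ssec:two}
Let $B$ be a ball, and let $L[m]$, $m\in\Z$, be links that agree outside $B$ and are given by the 2-braid $\sigma^m$ inside $B$. Let $C\subset B$ be a zero-framed light circle that goes positively around both strands, and put
\[
Y=A^{-1}v^3(C-\delta)+q+1.
\]
For a polynomial $\phi$, we read $\phi(Y)$ as a linear combination of parallel copies of $C$. Define
\begin{equation}\label{eq:eigen}
\beta_j=(-1)^jq^{j(j-1)/2}x^{n/2-j},\qquad y_j=q^j+q^{1-j}x^2 .
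\end{equation}
For $i\ne j$, the difference $y_i-y_j=(q^i-q^j)(1-q^{1-i-j}x^2)$ is a unit in $\OO$. Hence the Lagrange polynomials
\[
\ell_j(T)=\prod_{0\le i\le n,\ i\ne j}\frac{T-y_i}{y_j-y_i},\qquad 0\le j\le n,
\]
have coefficients in $\OO$.

\begin{lemma}\label{l:two}
Fix $n\ge0$ and a light link $J$ outside $B$. For all large $r$, all $m\in\Z$, and all polynomials $\phi$ over $\Q(v)$, we have with $x=q^r$
\[
\langle L[m],J\cup\phi(Y)\rangle_{r,n}=\sum_{j=0}^n\langle L[0],J\cup\ell_j(Y)\rangle_{r,n}\;\beta_j^m\,\phi(y_j).
\]
\end{lemma}

\begin{proof}
By (S2), $Y$ acts on $\lambda^j$ by $y_j$. By (S3), $\theta_r^{-1}\sigma$ acts on $\lambda^j$ by $\beta_j$ when $A=v^{1-n}$. The tangle outside $B$, including $J$ and the factor $\theta_r^{-w(L[0])}$, acts on $\lambda^j$ by some scalar $\tau_j\in\Bbbk$. The left side is therefore
\[
\sum_{j=0}^r w_j\,\beta_j^m\,\phi(y_j),\qquad w_j=\tau_j\,\frac{d_{\lambda^j}}{d_{(r)}}\Big|_{A=v^{1-n}}.
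\]
The first row of $\lambda^j$ contains $(r)$, and the second row has contents $-1,\dots,j-2$. So $d_{\lambda^j}/d_{(r)}$ lies in $\Bbbk$ and is divisible by $Av^c-A^{-1}v^{-c}$ for $-1\le c\le j-2$. If $j>n$, then the factor with $c=n-1$ gives $w_j=0$. For $j\le n$, we identify $w_j$ by taking $m=0$ and $\phi=\ell_j$.
\end{proof}

\subsection{Unknotted components}
\begin{lemma}\label{l:unknot}
The following hold.
\begin{itemize}
\item[$(i)$] Let $O$ be an unknot, and let $J$ be a light link that meets a spanning disk of $O$ only positively. Then there is a polynomial in $\Bbbk[x]$ whose value at $x=q^r$ is $\langle O,J\rangle_r$ for all $r$.
\item[$(ii)$] Fix $n\ge0$ and a partition $\lambda$. There is an element of $x^{n/2}\Q(v)[x]$ whose value at $x=q^r$, for all large $r$, is the scalar by which an encircling strand of color $(r)$ acts on the block $\lambda$ at $A=v^{1-n}$.
\end{itemize}
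\end{lemma}

\begin{proof}
Consider $(i)$. Cutting the complement of $O$ along the disk and using (S1), we write $J$ as a $\Bbbk$-linear combination of colored meridians of $O$. By (S2), each of these acts on $(r)$ by a polynomial in the power sums
\[
p_m((r))=\frac{A^m-A^{-m}}{v^m-v^{-m}}+A^mv^{-m}(x^m-1)\in\Bbbk[x].
\]

Consider $(ii)$. Let $\ell\ge1$ be at least the number of rows of $\lambda$, and put $\xi_s=v^{2-n}q^s$. At $A=v^{1-n}$ we have
\[
p_m(\lambda)=\sum_{i=1}^\ell\xi_{\lambda_i-i}^m-\sum_{s=-\ell}^{n-2}\xi_s^m .
\]
By (S2), the scalar in question is the coefficient of $z^r$ in
\[
\prod_{s=-\ell}^{n-2}(1-\xi_sz)\Big/\prod_{i=1}^{\ell}(1-\xi_{\lambda_i-i}z).
\]
The integers $\lambda_i-i$ are distinct and at least $-\ell$. Thus every factor of the denominator with $\lambda_i-i\le n-2$ cancels. By partial fractions, for large $r$ the coefficient of $z^r$ is a fixed linear combination of the powers $\xi_s^r=x^{s+1-n/2}$ with $s\ge n-1$.
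\end{proof}

\section{Seifert surfaces and powers of $x$}\label{sec:seifert}
In this section we show that at $a=q^{1-n}$ the invariants of Section \ref{sec:skein} are rational functions of $x$, and we bound their order at $x=0$. What matters later is that the light link changes the bound by an amount that does not depend on $n$.

\subsection{Bands}\label{ssec:bands}
By a Seifert surface we mean a compact oriented surface $\Sigma\subset S^3$, not necessarily connected, without closed components. We write $b(\Sigma)=1-\chi(\Sigma)$.

Consider the ball $B$ of Section \ref{ssec:two}. Seifert's algorithm gives a model surface for $\sigma^m$ in $B$, which consists of a half-disk to the left of the braid, a half-disk to the right, and $|m|$ half-twisted bands joining them. We write $\Sigma[m]$ for Seifert surfaces of the links $L[m]$ that agree outside $B$ and are given by this model inside $B$. The circle $C$ meets $\Sigma[0]$ once in each half-disk. Both intersections are positive, since $C$ has linking number $2$ with $L[0]$.

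\begin{lemma}\label{l:band}
Let $\gamma$ be a properly embedded arc in a Seifert surface $\Sigma$, and let $\epsilon=\pm1$. A small ball around $\gamma$ can be identified with $B$ so that $\Sigma=\Sigma[\epsilon]$. Then $\Sigma[0]$ is $\Sigma$ cut along $\gamma$, and $\Sigma[2\epsilon]$ is obtained by plumbing a Hopf band of sign $\epsilon$ to $\Sigma$ along $\gamma$.
\end{lemma}

\begin{proof}
Near $\gamma$, the surface is a flat rectangle with two opposite sides on the link. The model for $\sigma^\epsilon$ is obtained from such a rectangle by twisting the ball half a turn. This gives the identification, with $\gamma$ as the co-core of the band, and the statement about $\Sigma[0]$.

The second band of $\Sigma[2\epsilon]$ is attached once to each of the two sides of the rectangle that lie on the link, and so runs parallel to $\gamma$. Together with the rectangle it forms the Hopf band of $\sigma^{2\epsilon}$. This is the required plumbing. It lies on one or the other side of $\Sigma$ depending on whether the second band is placed above or below the first, and both choices give $\Sigma[2\epsilon]$.
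\end{proof}

\subsection{The degree bound}
\begin{proposition}\label{prp:bound}
Let $\Sigma$ be a Seifert surface for $L$, and let $J$ be a light link transverse to $\Sigma$, with $\nu$ negative intersection points. For each $n\ge0$ there is a unique element
\[
G_n(L,J)\in x^{-nb(\Sigma)/2-\nu}\,\OO
\]
whose value at $x=q^r$ is $\langle L,J\rangle_{r,n}$ for all large $r$.
\end{proposition}

\begin{proof}
We first reduce to the case $\nu=0$. Join a negative intersection point to $\partial\Sigma$ by an arc in $\Sigma$ that avoids the other intersection points. Near this arc, $L\cup J$ is the inverse of the positive full twist $\mathsf{M}$ on strands of colors $(r)$ and $(1)$. By (S3) we have $(\mathsf{M}-x)(\mathsf{M}-q^{-1})=0$, that is,
\begin{equation}\label{eq:quadratic}
\mathsf{M}^{-1}=q+x^{-1}-qx^{-1}\mathsf{M}.
\end{equation}
On the right side, the negative intersection has been removed or replaced by a positive one, at the cost of at most one factor $x^{-1}$. We may thus assume that all intersections are positive.

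Next, suppose that $\Sigma$ is a union of $d$ disks, so that $b(\Sigma)=1-d$. Near each disk, $J$ is a bundle of parallel strands encircled by a component of $L$. By (S2), we can erase this component if we insert in the bundle a linear combination of the central idempotents of the Hecke algebra. By Lemma \ref{l:unknot}$(ii)$, the coefficients come from $x^{n/2}\Q(v)[x]$. The idempotents are combinations of braids that do not depend on $r$, and they create no intersections with the other disks. We erase $d-1$ components in this way and apply Lemma \ref{l:unknot}$(i)$ to the last one. This gives an element of $x^{n(d-1)/2}\Q(v)[x]$, as required.

In general, we use induction on the first Betti number of $\Sigma$. Pick a non-separating arc $\gamma\subset\Sigma$ disjoint from $J$, and write $\Sigma=\Sigma[1]$ as in Lemma \ref{l:band}. By Lemma \ref{l:two},
\[
\langle L,J\rangle_{r,n}=\sum_{j=0}^n\beta_j\,\langle L[0],J\cup\ell_j(Y)\rangle_{r,n}.
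\]
The link $J$ and all copies of $C$ meet $\Sigma[0]$ positively, so the inductive hypothesis applies to each term. Since $b(\Sigma[0])=b(\Sigma)-1$ and $\beta_j\in x^{-n/2}\OO$, the result follows.
\end{proof}

We extend $G_n(L,J)$ linearly in $J$, allowing coefficients in $\OO$. Lemma \ref{l:two} and Proposition \ref{prp:bound} then give the following.

\begin{corollary}\label{c:channels}
Let $J$ be a light link outside $B$ with $\nu$ negative intersections with $\Sigma[0]$. For each $n\ge0$ there are $w_0,\dots,w_n\in x^{-nb(\Sigma[0])/2-\nu}\OO$ such that, for all $m\in\Z$ and all polynomials $\phi$ over $\OO$,
\[
G_n(L[m],J\cup\phi(Y))=\sum_{j=0}^nw_j\,\beta_j^m\,\phi(y_j).
\]
\end{corollary}

\section{From Hopf plumbing to power series}\label{sec:plumbing}
In this section we show that, for a fibered link, the functions $G_n$ are specializations of a single series. We write
\[
\omega_n=(-1)^nq^{n(n-1)/2}.
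\]
We often use the fact that an element of $\Bbbk$ is zero if it vanishes at $A=v^{1-n}$ for infinitely many $n$.

\begin{definition}\label{d:uniform}
A Seifert surface $\Sigma$ with boundary $L$ is \emph{uniform with exponent $h$} if, for every light link $J$, there is a Laurent series $f(\Sigma,J)\in\Bbbk((x))$ such that
\[
G_n(L,J)=x^{-nb(\Sigma)/2}\,\omega_n^h\,f(\Sigma,J)\big|_{A=v^{1-n}}\quad\text{for all }n\ge0,
\]
and if $f(\Sigma,\varnothing)\in1+x\Bbbk[[x]]$.
\end{definition}

By \eqref{eq:quadratic} and Lemma \ref{l:unknot}$(i)$, a disk is uniform with exponent $0$. The next result is the central step of the paper.

\begin{proposition}\label{prp:plumbing}
Let $\Sigma_2$ be obtained from $\Sigma_1$ by plumbing a Hopf band of sign $\epsilon$. Then $\Sigma_1$ is uniform if and only if $\Sigma_2$ is uniform. Their exponents satisfy $h_2=h_1+1$ if $\epsilon=1$, and $h_2=h_1$ if $\epsilon=-1$.
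\end{proposition}

\begin{proof}
By Lemma \ref{l:band}, we can write $\Sigma_m=\Sigma[\epsilon m]$ for $m=1,2$. Put $\Sigma_0=\Sigma[0]$ and $L_m=\partial\Sigma_m$, so that $b(\Sigma_m)=b(\Sigma_0)+m$. Inside $B$, the link $L_m$ is a trivial tangle, and $B$ is a regular neighborhood of this tangle together with an arc joining its two strands. Hence any light link in the complement of $L_m$ can be isotoped out of $B$. It therefore suffices to consider a light link $J$ outside $B$. Let $\nu$ be the number of its negative intersections with $\Sigma_0$.

We begin by ordering the terms of Corollary \ref{c:channels} in a way that does not refer to $n$. For $i\ge0$, define $s_i,\eta_i\in\Bbbk[x]$ and a constant $\kappa_n$ by
\begin{align*}
s_i&=(-1)^iq^{-i(i-1)/2}x^i, & \eta_i&=q^i+q^{1-i}x^2, & \kappa_n&=1, &&\text{if }\epsilon=-1,\\
s_i&=(-1)^iq^{i(i-1)/2}a^ix^i, & \eta_i&=a^{-1}q^{1-i}+aq^ix^2, & \kappa_n&=\omega_n, &&\text{if }\epsilon=1.
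\end{align*}
For $0\le i\le n$, put $j=i$ if $\epsilon=-1$ and $j=n-i$ if $\epsilon=1$. By \eqref{eq:eigen}, at $a=q^{1-n}$ we have
\[
\beta_j^{\epsilon}=\kappa_n\,x^{-n/2}s_i,\qquad y_j=\eta_i .
\]
Corollary \ref{c:channels} then says that, at $a=q^{1-n}$,
\begin{equation}\label{eq:moments}
I_n^m(\phi):=x^{nb(\Sigma_m)/2}\kappa_n^{-m}\,G_n(L_m,J\cup\phi(Y))=\sum_{i=0}^nu_i\,s_i^m\,\phi(\eta_i),
\end{equation}
where the $u_i$ do not depend on $m$ or $\phi$, and $\val u_i\ge-\nu$.

Let $\phi_k(T)=\prod_{i<k}(T-\eta_i)$. This polynomial vanishes at $\eta_i$ for $i<k$, and $\val s_i=i$. Therefore
\begin{equation}\label{eq:decay}
\val I_n^m(\phi_k)\ge mk-\nu\quad\text{for all }n,\qquad I_n^m(\phi_k)=0\quad\text{for }k>n.
\end{equation}

The differences $\eta_i-\eta_{i'}$, $i\ne i'$, are units in $\Bbbk[[x]]$. We can thus form the divided differences
\[
c_k^{\pm}=\sum_{i=0}^k s_i^{\pm1}\prod_{0\le i'\le k,\ i'\ne i}(\eta_i-\eta_{i'})^{-1}\in\Bbbk((x)).
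\]
They do not depend on $n$, and they satisfy $c_0^\pm=1$, $\val c_k^+\ge0$, and $\val c_k^-\ge-k$. Newton's interpolation formula reads $s_i^{\pm1}=\sum_{k\le i}c_k^\pm\phi_k(\eta_i)$. Inserting it in \eqref{eq:moments}, we get at $a=q^{1-n}$
\begin{equation}\label{eq:newton}
I_n^2(1)=\sum_{k\ge0}c_k^+\,I_n^1(\phi_k),\qquad I_n^1(1)=\sum_{k\ge0}c_k^-\,I_n^2(\phi_k).
\end{equation}

Suppose now that $\Sigma_m$ is uniform, where $m=1$ or $m=2$. The series $f(\Sigma_m,J\cup\phi_k(Y))$ is defined by linearity, and it specializes to $\kappa_n^m\omega_n^{-h_m}I_n^m(\phi_k)$ for every $n$. Since the bound \eqref{eq:decay} does not depend on $n$, we conclude that
\[
\val f(\Sigma_m,J\cup\phi_k(Y))\ge mk-\nu .
\]
According to whether $m=1$ or $m=2$, define
\begin{equation}\label{eq:plumbing}
f(\Sigma_2,J)=\sum_{k\ge0}c_k^+\,f(\Sigma_1,J\cup\phi_k(Y))\quad\text{or}\quad f(\Sigma_1,J)=\sum_{k\ge0}c_k^-\,f(\Sigma_2,J\cup\phi_k(Y)).
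\end{equation}
In both cases the $k$th term has order at least $k-\nu$, so the sum converges in $\Bbbk((x))$. By \eqref{eq:newton}, it has the specializations required in Definition \ref{d:uniform}, with $\omega_n^{h_2}=\kappa_n\omega_n^{h_1}$. Finally, if $J=\varnothing$ then $\nu=0$. Only the term $k=0$ then contributes to the constant coefficient, which is therefore $1$.
\end{proof}

Giroux and Goodman \cite{GG} proved that every fiber surface in $S^3$ is obtained from a disk, up to isotopy, by a finite sequence of plumbings and deplumbings of Hopf bands of either sign. Together with Proposition \ref{prp:plumbing}, this gives the following.

\begin{theorem}\label{t:uniform}
Every fiber surface in $S^3$ is uniform. Its exponent is the number of plumbings minus the number of deplumbings of positive Hopf bands in any such sequence.
\end{theorem}

\section{The loop expansion}\label{sec:loop}
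In this section we relate the functions $G_n$ to the loop expansion. This lets us pass from the values $N=1-n$ to all $N$ and prove Theorem \ref{t:main}. Until Section \ref{ssec:proofmain}, $K$ is an arbitrary knot and $G_n=G_n(K,\varnothing)$.

\subsection{Dependence on the color and the rank}
The following lemma is a form of the usual large $N$ power counting.

\begin{lemma}\label{l:weights}
There are polynomials $\pi_k(r,N)$ over $\Q$ such that, for all $r\ge0$,
\[
\log P_r(K;e^{N\hbar},e^\hbar)=\sum_{k\ge2}\pi_k(r,N)\,\hbar^k .
\]
Each $\pi_k$ has total degree at most $k+1$, is divisible by $N-1$, and is invariant under $r\mapsto-r-N$.
\end{lemma}

\begin{proof}
For fixed $r$, the coefficients on the left are polynomials in $N$, so we may take $N$ to be a positive integer. Then $P_r$ is obtained by applying the weight system of $\mathfrak{gl}_N$ and $S^r\C^N$ to the Kontsevich integral of $K$ divided by that of the unknot, see \cite{LZ,LM}. The logarithm of this quotient is a series of connected Jacobi diagrams \cite{BN}. Their degrees are at least $2$, because the framing is zero. It is thus enough to consider the weight of one connected diagram of degree $k\ge2$ with $\ell$ legs.

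The underlying graph has Euler characteristic $\ell-k$. Its weight is a signed sum over oriented thickenings of the graph, each of which has at most $2+k-\ell$ boundary components. At least one of these components contains a leg, and each component without legs contributes a factor $N$. Realize $S^r\C^N$ as the polynomials of degree $r$ in $z_1,\dots,z_N$. A thickening then contributes $N^e$, with $e\le1+k-\ell$, times an operator
\[
\sum_{i_1,\dots,i_\ell}z_{i_1}\partial_{i_{\rho(1)}}\cdots z_{i_\ell}\partial_{i_{\rho(\ell)}},
\]
where $\rho$ is a permutation. Put this operator in normal order. Each contraction removes one $z$ and one $\partial$, and creates at most one factor $N$. A normally ordered term with $l$ derivatives is $\mathcal E(\mathcal E-1)\cdots(\mathcal E-l+1)$, where $\mathcal E=\sum_i z_i\partial_i$ acts by $r$. The operator is therefore a polynomial of total degree at most $\ell$ in $(\mathcal E,N)$. This gives the degree bound.

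Every leg ends at a trivalent vertex. The tensor of the diagram hence lies in $\mathfrak{sl}_N^{\otimes\ell}$, and it vanishes when $N=1$. It is also invariant under the automorphism $X\mapsto-X^T$, which preserves the trace form. On $\mathfrak{sl}_N$, this automorphism is induced by $z_i\mapsto\partial_i$, $\partial_i\mapsto-z_i$, which takes $\mathcal E$ to $-\mathcal E-N$. The symmetry follows.
\end{proof}

\begin{lemma}\label{l:Gn}
Let $K$ have genus $g$. Then $G_n$ is a Laurent polynomial in $x$ over $\Q(q)$, with exponents between $-ng$ and $ng$, and $G_n(q^r,q)=P_r(K;q^{1-n},q)$ for all $r\ge0$. Moreover, $G_0=1$ and $G_1=\Delta_K$.
\end{lemma}

\begin{proof}
By Proposition \ref{prp:bound}, $G_n\in x^{-ng}\OO$. Write $G_n=\Gamma/\Gamma'$ with coprime $\Gamma,\Gamma'\in\Q[v^{\pm1},x^{\pm1}]$. Suppose that $\Gamma'$ has a factor $1\pm v^sx$. By \eqref{eq:Pint}, $1\pm v^{s+2r}$ then divides $\Gamma|_{x=q^r}$ in $\Q[v^{\pm1}]$, for all large $r$. It therefore divides the fixed non-zero Laurent polynomial $\Gamma|_{x=\mp v^{-s}}$ for all large $r$, which is impossible. So $G_n$ is a Laurent polynomial in $x$. By \eqref{eq:Pint} it is invariant under $v\mapsto-v$, and hence has coefficients in $\Q(q)$.

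Both $G_n(e^{r\hbar},e^\hbar)$ and $P_r(K;e^{(1-n)\hbar},e^\hbar)$ are Laurent series in $\hbar$ whose coefficients are polynomials in $r$. They agree for large $r$, and so for all $r$. The symmetry in Lemma \ref{l:weights} gives $G_n(q^{n-1}x^{-1},q)=G_n(x,q)$, and with it the upper bound on the exponents. Divisibility by $N-1$ gives $G_0=1$.

If $n=1$, then $\beta_j-\beta_j^{-1}=x^{1/2}-x^{-1/2}$ for $j=0,1$. By Corollary \ref{c:channels}, $G_1(L,\varnothing)$ satisfies the Conway skein relation. It equals $1$ on the unknot, so $G_1=\Delta_K$.
\end{proof}

\begin{proposition}\label{prp:loop}
The expansion \eqref{eq:loop} holds with $E_m\in\RR[N]$ of degree at most $m+1$ in $N$. For $N=1-n$, its right side is the expansion of $G_n(x,e^\hbar)$ in powers of $\hbar$.
\end{proposition}

\begin{proof}
Put $p=r\hbar$. By Lemma \ref{l:weights}, $\log P_r$ is a sum of monomials $r^i(N-1)^j\hbar^k=p^i(N-1)^j\hbar^{k-i}$ with $1\le j\le k-i+1$. Thus $\log P_r=\sum_{m\ge0}E_m\hbar^m$, where $E_m\in\Q[[p]][N]$ has degree at most $m+1$ in $N$ and is divisible by $N-1$.

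The substitution $p=r\hbar$ is an injective map $\Q[[p]]((\hbar))\to\Q[r]((\hbar))$. Lemma \ref{l:Gn} therefore shows that
\[
G_n(e^p,e^\hbar)=\exp\Big(\sum_{m\ge0}E_m\big|_{N=1-n}\,\hbar^m\Big).
\]
Taking $n=1$, we find $E_0=(1-N)\log\Delta_K(e^p)$. It follows that $G_n$ is regular at $q=1$, where it equals $\Delta_K^n$. Hence, for $m\ge1$ and all $n\ge0$, the series $E_m|_{N=1-n}$ is an element of $\RR$ evaluated at $x=e^p$. Lagrange interpolation in $N$ now gives $E_m\in\RR[N]$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}\label{ssec:proofmain}
Let $\Sigma$ be the fiber surface of $K$, so that $b(\Sigma)=2g$. Let $h$ be its exponent, and put $f_K=f(\Sigma,\varnothing)$. By Theorem \ref{t:uniform},
\begin{equation}\label{eq:Gf}
G_n=x^{-ng}\,\omega_n^h\,f_K\big|_{A=v^{1-n}}\quad\text{for all }n\ge0.
\end{equation}
The left side is invariant under $v\mapsto-v$. Using odd $n$, we see that $f_K$ is invariant under $(A,v)\mapsto(A,-v)$. Using even $n$, we see that it is invariant under $(A,v)\mapsto(-A,-v)$. So its coefficients lie in $\Q(q)[a^{\pm1}]$.

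For $N=1-n$, the first factor in \eqref{eq:F} equals $x^{-ng}\omega_n^h$. Property $(i)$ thus follows from \eqref{eq:Gf} and Lemma \ref{l:Gn}. It determines $h$, because the lowest coefficient of $G_2$ is $q^h$, and it then determines $f_K$.

Consider $(ii)$, and let $\DD$ be a recursion. By Remark \ref{r:prefactor}, $\DD F_K$ is the first factor in \eqref{eq:F} times a series $\tilde f\in\Q(q)[a^{\pm1}]((x))$. Let $N$ be a sufficiently negative integer. By $(i)$, the value of $\DD F_K$ at $a=q^N$ is a Laurent polynomial in $x$ that vanishes at $x=q^r$ for all large $r$. It is therefore zero. Thus $\tilde f$ vanishes at infinitely many values of $a$, and $\tilde f=0$.

Consider $(iii)$. By $(i)$ with $N=0$, we have $(-1)^hx^g\Delta_K\in1+x\Z[x]$. The claim is that
\[
f_K(x,e^{N\hbar},e^\hbar)=\big((-1)^hx^g\Delta_K\big)^{1-N}\exp\Big(-\frac{hN(N-1)}{2}\,\hbar+\sum_{m\ge1}E_m(x,N)\,\hbar^m\Big),
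\]
where the right side is expanded at $x=0$. On each side, the coefficient of every monomial $x^k\hbar^m$ is a polynomial in $N$. By \eqref{eq:Gf} and Proposition \ref{prp:loop}, the two sides agree for all integers $N\le1$. They therefore agree for all $N$.
\qed

\begin{remark}
By Lemma \ref{l:weights}, the right side of \eqref{eq:loop} is invariant under $x\mapsto a^{-1}x^{-1}$. Hence $F_K(a^{-1}x^{-1},a,q)$ resums the expansion of the same functions at $x=\infty$. This is the Weyl symmetry predicted in \cite{EGGKPS}.
\end{remark}

\section{Integrality}\label{sec:integrality}
In this section we prove Theorems \ref{t:product} and \ref{t:all}. The idea is that the generating function of the $P_r$, the series $\Psi_K$, and the series $f_K$ are related by transforms that preserve product expansions.

\subsection{Admissible series}
We consider power series over $\Q(v)$ with constant term $1$. Their coefficients may be Laurent polynomials in further variables. Let
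\[
\Exp(\varphi)=\exp\Big(\sum_{k\ge1}\varphi^{(k)}/k\Big),
\]
where $\varphi^{(k)}$ is obtained from $\varphi$ by raising every variable, including $v$, to the $k$th power. Let $\Log$ be the inverse operation. For a monomial $\mathsf m$, we have $\Exp(\mathsf m/(1-q))=(\mathsf m;q)_\infty^{-1}=\sum_k\mathsf m^k/(q;q)_k$.

Following \cite{KS}, we call a series $\Phi$ \emph{admissible} if all coefficients of $(1-q)\Log\Phi$ lie in $\Z[v^{\pm1}]$. Products and quotients of admissible series are admissible, and $\Log$ commutes with substituting monomials for variables. We use two known results.

\begin{theorem}[{\cite[Theorem 9]{KS}}]\label{t:KS}
Let $\Phi=\sum_\gamma\Phi_\gamma z^\gamma$ be an admissible power series in variables $z_1,\dots,z_s$, and let $S$ be a symmetric integer $s\times s$ matrix. Then $\sum_\gamma(-v)^{\gamma^TS\gamma}\,\Phi_\gamma z^\gamma$ is admissible.
\end{theorem}

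\begin{theorem}[\cite{LP}]\label{t:LP}
For every knot $K$, the series $\sum_{r\ge0}d_{(r)}P_r(K;a,q)\,w^r$ is admissible, as a power series in $w$ with Laurent variable $A$.
\end{theorem}

Theorem \ref{t:LP} is the case of symmetric colors of the Labastida--Mari\~no--Ooguri--Vafa conjecture.

Theorem \ref{t:KS} also holds when a Laurent variable $t$ is present. To check this up to a given degree in the other variables, truncate $\Log\Phi$ in that degree, and multiply each of the other variables by a large power of $t$. The result is a power series, and $S$ is replaced by a congruent integer matrix. In particular, after rescaling variables by powers of $v$, we see that the following \emph{twists} preserve admissibility:
\begin{itemize}
\item multiplying each monomial by $q^{ij}$, where $i$ and $j$ are its exponents in two given variables;
\item multiplying each monomial by $\omega_i^{\pm1}$, where $i$ is its exponent in a given variable.
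\end{itemize}

\begin{lemma}\label{l:reduced}
For every knot $K$, the series $\Phi_K=\sum_{r\ge0}P_r(K;a,q)\,w^r/(q;q)_r$ is admissible.
\end{lemma}

\begin{proof}
We have $d_{(r)}=(v/A)^r(a;q)_r/(q;q)_r$. Rescale $w$ by $A/v$ in Theorem \ref{t:LP}, multiply by $(t;q)_\infty$, and twist in the variables $w$ and $t$. This shows that
\[
\sum_{r\ge0}P_r\,\frac{(a;q)_r\,(q^rt;q)_\infty}{(q;q)_r}\,w^r
\]
is admissible. For each power of $w$, in this series and in its $\Log$, the exponents of $a$ are bounded below. We may therefore put $t=a$, and each coefficient of the new $\Log$ is a finite sum of old coefficients. The resulting series is $(a;q)_\infty\Phi_K$, and the lemma follows.
\end{proof}

\subsection{A discrete Fourier transform}
For $\Phi(z,t)\in\Q(q)[t^{\pm1}][[z]]$ and a new variable $w$, define
\[
\FF\Phi=\sum_{k\ge0}\Phi(z,q^k)\,\frac{w^k}{(q;q)_k}\in\Q(q)[[z,w]].
\]
Thus $\FF$ is linear over $\Q(q)[[z]]$, and $\FF(t^j)=(q^jw;q)_\infty^{-1}$.

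\begin{lemma}\label{l:fourier}
Suppose that $\Phi\equiv1$ modulo $z$. Then $\Phi$ is admissible if and only if $\FF\Phi$ is admissible.
\end{lemma}

\begin{proof}
We obtain $\FF\Phi$ by dividing $\Phi$ by $(w;q)_\infty$, twisting in $w$ and $t$, and putting $t=1$. This proves one direction.

Suppose conversely that $\FF\Phi$ is admissible, and write $\Log\Phi=\sum_{d\ge1}\varphi_d(t)z^d$. Assume inductively that $(1-q)\varphi_e\in\Z[q^{\pm1},t^{\pm1}]$ for $e<d$. Then $\Phi'=\Exp(\sum_{e<d}\varphi_ez^e)$ is admissible, and so is $\FF\Phi'$. Since $\Phi\equiv\Phi'+\varphi_dz^d$ modulo $z^{d+1}$, we have
\[
\Log\FF\Phi-\Log\FF\Phi'\equiv z^d\,(w;q)_\infty\,\FF\varphi_d\pmod{z^{d+1}}.
\]
Hence $(1-q)(w;q)_\infty\FF\varphi_d\in\Z[q^{\pm1}][[w]]$. Write $\varphi_d=\sum_{j\ge j_0}e_jt^j$, and multiply by $(q^{j_0}w;q)_\infty/(w;q)_\infty$, which also lies in $\Z[q^{\pm1}][[w]]$. We find that
\[
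(1-q)\sum_{j\ge j_0}e_j\,(q^{j_0}w;q)_{j-j_0}\in\Z[q^{\pm1}][w].
\]
The polynomials $(q^{j_0}w;q)_{j-j_0}$ have distinct degrees in $w$, and their leading coefficients are units in $\Z[q^{\pm1}]$. So $(1-q)e_j\in\Z[q^{\pm1}]$ for all $j$, which completes the induction.
\end{proof}

\subsection{Proof of Theorem \ref{t:all}}
The polynomials $G_n$ are those of Lemma \ref{l:Gn}. Consider the double series
\[
\sum_{r,n\ge0}P_r(K;q^{1-n},q)\,\frac{w^r}{(q;q)_r}\,\frac{z^n}{(q;q)_n}.
\]
It is the transform of $\Phi_K$ with respect to the Laurent variable $t=q/a$. It is therefore admissible, by Lemmas \ref{l:reduced} and \ref{l:fourier}. By Lemma \ref{l:Gn}, it is also the transform of $\Psi_K$ with respect to the Laurent variable $x$. Since $G_0=1$, Lemma \ref{l:fourier} shows that $\Psi_K$ is admissible. In other words,
\begin{equation}\label{eq:Psi}
\Psi_K=\Exp\Big(\frac1{1-q}\sum_{d\ge1}M_d(x,q)\,z^d\Big),\qquad M_d=\sum_{i,j}M_{d,i,j}\,x^iq^j\in\Z[x^{\pm1},q^{\pm1}].
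\end{equation}
This is the product formula. The bound $|i|\le dg$ and the identity $M_1=\Delta_K$ follow from Lemma \ref{l:Gn}.
\qed

\subsection{Proof of Theorem \ref{t:product}}
By \eqref{eq:Gf},
\[
\Psi_K(x^gz,x,q)=\sum_{n\ge0}\omega_n^h\,f_K(x,q^{1-n},q)\,\frac{z^n}{(q;q)_n}.
\]
This series is admissible, and we can remove the factors $\omega_n^h$ by twisting. What remains is the transform of $f_K$ with respect to $t=q/a$. By Lemma \ref{l:fourier}, $f_K$ is admissible.

Since $f_K(x,q,q)=1$, each coefficient of $(1-q)\Log f_K$ vanishes at $a=q$. Thus
\begin{equation}\label{eq:Omega}
f_K=\Exp\Big(\frac{q-a}{1-q}\sum_{d\ge1}\Omega_d(a,q)\,x^d\Big),\qquad\Omega_d=\sum_{i,j}\Omega_{d,i,j}\,a^iq^j\in\Z[a^{\pm1},q^{\pm1}],
\end{equation}
which is the product formula.

The coefficient of $\mathsf m^l$ in $(\mathsf m;q)_\infty^{\pm1}$ is a unit of $\Z[q^{\pm1}]$ divided by $(q;q)_l$. The statement about denominators then follows because $q$-multinomial coefficients are polynomials. Finally, at $a=q^N$ each quotient in the product reduces to finitely many factors $(1-q^sx^d)^{\pm1}$.
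\qed

\section{Examples}\label{sec:examples}

\subsection{The trefoil and other torus knots}
Let $K$ be the closure of $\sigma^{-m}$, with $m$ odd and positive. Then $g=(m-1)/2$ and $h=0$. In the proof of Lemma \ref{l:two} we have $\tau_j=1$, so $G_n=\sum_j\beta_j^{-m}d_{\lambda^j}/d_{(r)}$. Inserting the formula for $d_\lambda$ in (S1), we get
\[
f_K=\frac{(ax;q)_\infty}{(qx;q)_\infty}\sum_{j\ge0}q^j\,\frac{(a/q;q)_j}{(q;q)_j}\,(1-q^{1-2j}x^2)\,\frac{(q^{2-j}x^2;q)_\infty}{(aq^{-j}x^2;q)_\infty}\,\big((-1)^jq^{-j(j-1)/2}x^j\big)^m .
\]
For the left-handed trefoil, $m=3$, the exponents in \eqref{eq:Omega} are
\[
\sum_{d}\Omega_d\,x^d=x-x^2-x^3+q^{-1}(1-a)\,x^5+O(x^6).
\]
At $a=1$ this gives $f_K=1-x+x^2+O(x^6)$, as it should. At $a=q^2$ it gives
\[
(1-qx)f_K=1-qx^2-qx^3+x^5+O(x^6).
\]
Up to normalization, these are the first terms of the trefoil series of \cite{GM}, whose variable is our $qx$.

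\subsection{The Links--Gould polynomial}
For any knot, the coefficient of $z^2$ in \eqref{eq:Psi} gives
\[
G_2(x,q)=\frac{1+q}{2}\,\Delta_K(x)^2+\frac{1-q}{2}\,\Delta_K(x^2)+(1-q^2)\,M_2(x,q).
\]
The integrality of $M_2$ thus contains the two known specializations $G_2(x,1)=\Delta_K(x)^2$ and $G_2(x,-1)=\Delta_K(x^2)$ of the Links--Gould polynomial, see \cite{DIL,KP}.

\section{Disk potentials and the deformed Alexander polynomial}\label{sec:disk}
In this section we take classical limits and compare them with the geometric picture of \cite[Section 8]{DE}.

Let $\mathcal P(x,N)$ denote the right side of \eqref{eq:loop}, and put $t=N\hbar$. By Proposition \ref{prp:loop}, $E_m(x,N)-E_m(x,N+1)$ has degree at most $m$ in $N$. The ratio $\mathcal P(x,N)/\mathcal P(x,N+1)$ therefore lies in $\RR[[\hbar,t]]$. We call its value at $\hbar=0$ the \emph{deformed Alexander polynomial} and write it as
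\[
\Delta_K(x,a)\in\RR[[a-1]],\qquad a=e^t.
\]
It is defined for every knot, and $\Delta_K(x,1)=\Delta_K(x)$.

\subsection{Fibered knots}
Let $K$ be fibered, and put $\Omega_{d,i}=\sum_j\Omega_{d,i,j}$. By \eqref{eq:Omega}, the \emph{disk potential}
\[
U_K(x,a):=\lim_{q\to1}(1-q)\log f_K=\sum_{d,i}\Omega_{d,i}\big(\Li_2(a^ix^d)-\Li_2(a^{i+1}x^d)\big)
\]
exists and is an integer combination of dilogarithms.

\begin{proposition}\label{prp:diskfibered}
The series $y=a^g\exp(-x\partial_xU_K)$ has coefficients in $\Z[a^{\pm1}]$, and it satisfies $\sum_k\alpha_k(x,a,1)\,y^k=0$ for every recursion $\sum_k\alpha_k\hat y^k$. Moreover, after expansion at $x=0$,
\[
\Delta_K(x,a)=(-1)^hx^{-g}a^{-h}\exp(\partial_tU_K)\in x^{-g}\,\Z[a^{\pm1}][[x]].
\]
\end{proposition}

\begin{proof}
By \eqref{eq:Omega} and Remark \ref{r:prefactor}, the ratios $(\hat y^kF_K)/F_K$ and $F_K/(\hat bF_K)$ have coefficients in $\Z[a^{\pm1},q^{\pm1}]$. Their values at $q=1$ are $y^k$ and $(-1)^hx^{-g}a^{-h}\exp(\partial_tU_K)$, respectively. The two claims then follow from parts $(ii)$ and $(iii)$ of Theorem \ref{t:main}.
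\end{proof}

Thus $U_K$ parametrizes a branch of the $Q$-deformed $A$-polynomial of Aganagic and Vafa \cite{AV}, and its $t$-derivative at $t=0$ gives the Alexander polynomial. This is the counterpart of the formula in \cite[Section 8.3]{DE}. The additional factor $1-x$ there is the contribution of the unknot, which our reduced normalization removes.

\subsection{Non-fibered knots}
For general $K$, the dual series of Theorem \ref{t:all} still expresses the deformation in terms of integers. Put $M_{d,i}=\sum_jM_{d,i,j}$.

\begin{proposition}\label{prp:diskall}
For any knot $K$, the series $z=(1-a^{-1})/\Delta_K(x,a)$ is the unique solution that vanishes at $a=1$ of
\[
a^{-1}=\prod_{d,i}(1-x^iz^d)^{d\,M_{d,i}}.
\]
Consequently, $\Delta_K(x,a)\in\Z[x^{\pm1},\Delta_K^{-1}][[a-1]]$. If $\Delta_K$ has breadth $2g$, then $x^g\Delta_K(x,a)$ expands as a power series in $x$ and $a-1$.
\end{proposition}

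\begin{proof}
By \eqref{eq:Psi}, we have $\Psi_K(qz,x,q)=R\,\Psi_K(z,x,q)$, where $R=\sum_kR_kz^k$ has coefficients in $\Z[x^{\pm1},q^{\pm1}]$. The value of $R$ at $q=1$ is the product in the statement. Comparing coefficients of $z^n$ gives
\[
q^n=\sum_{k\ge0}R_k\,\prod_{i=0}^{k-1}(1-q^{n-i})\cdot\frac{\mathcal P(x,N+k)}{\mathcal P(x,N)},\qquad N=1-n,
\]
where the terms with $k>n$ vanish. Write $q=e^\hbar$ and $q^n=e^{\hbar-t}$. The $k$th term then lies in the $k$th power of the ideal $(\hbar,t)$, so both sides define elements of $\RR[[\hbar,t]]$. They agree when $t=(1-n)\hbar$ for every $n\ge0$, and are therefore equal. Setting $\hbar=0$ gives the equation for $z$.

The right side of that equation is $1-\Delta_Kz+O(z^2)$, with coefficients in $\Z[x^{\pm1}]$. Inverting this series gives uniqueness and integrality. For the last claim, substitute $z=x^g\zeta$. Since $|i|\le dg$, the equation then has coefficients in $\Z[x]$. Its linear coefficient $-x^g\Delta_K$ is invertible in $\Q[[x]]$ when $\Delta_K$ has breadth $2g$.
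\end{proof}

Proposition \ref{prp:diskall} is a HOMFLYPT analogue of the conjecture in \cite[Section 8.4]{DE}. That conjecture concerns holomorphic disks with negative punctures and is not settled here. The resummation of the loop expansion at positive $N$ for non-fibered knots also lies beyond our method.

\end{document}
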